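\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\ep}{\varepsilon}
\newcommand{\meas}{\operatorname{meas}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Weyl's Inequality for Forms in Many Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an integer polynomial of degree $d\ge 8$ in $n$ variables,
whose leading form has Birch rank $\rho$. We prove that
\[\sum_{|\x|\le N}e(\alpha f(\x))\ll_{f,\alpha}N^{n-\rho(3/5)^d/(8d)}\]
for every real algebraic irrational $\alpha$. Birch's form of Weyl's
inequality saves only about $\rho2^{-d}$ in the exponent. As an
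application we count the solutions of $|F(\x)-\lambda G(\y)|<\xi$, for
algebraic irrational $\lambda$, when $F$ and $G$ are arbitrary
non-singular forms of large degree $d$ in at least $1.83^d$ variables.
The proof uses rational approximations with smooth denominators, and we
raise the best known exponent for these from $6/17$ to $5/14$.
\end{abstract}

\maketitle

\section{Introduction}
Let $f\in\Z[x_1,\dots,x_n]$ have degree $d\ge3$. Our subject is the
exponential sum
\[S(\alpha,N)=S_f(\alpha,N)=\sum_{\x\in\Z^n,\;|\x|\le N}e(\alpha f(\x)),\]
where $e(x)=\exp(2\pi ix)$ and $|\x|=\max|x_i|$. The \emph{Birch rank}
of a form $F$ is the codimension in $\C^n$ of the variety
$\nabla F=\mathbf{0}$, so that a non-singular form has rank $n$. We
write $\rho$ for the rank of the leading form of $f$.

Suppose that
\begin{equation}\label{app}
|\alpha-a/b|\le b^{-2},\qquad (a,b)=1.
\end{equation}
Birch's extension \cite{Birch} of Weyl's method then gives
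\begin{equation}\label{BW}
S(\alpha,N)\ll_{f,\ep}N^{n+\ep}
\left(b^{-1}+bN^{-d}\right)^{\rho/((d-1)2^{d-1})}.
\end{equation}
For an algebraic irrational $\alpha$, Roth's theorem lets us take $b$
close to the optimal size $N^{d/2}$, and the outcome is
\begin{equation}\label{BA}
S(\alpha,N)\ll_{f,\alpha,\ep}N^{n-\rho d/((d-1)2^d)+\ep}.
\end{equation}

The value of these bounds lies in the fact that the saving is
proportional to $\rho$. Vinogradov's method, applied to a single
variable, saves a power of $N$ which does not grow with $\rho$. The
price is the factor $2^d$, which comes from $d-1$ uses of Cauchy's
inequality. As far as we know, the base $2$ has not been reduced for
general $f$ and any specified $\alpha$. We shall reduce it for all
algebraic irrationals.

\begin{theorem}\label{alg}
Let $d\ge8$ and let $\alpha\in\R-\Q$ be algebraic. Then
\[S(\alpha,N)\ll_{f,\alpha}N^{n-\rho(3/5)^d/(8d)}.\]
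If $\alpha$ is quadratic then
\[S(\alpha,N)\ll_{f,\alpha}N^{n-\rho2^{-d/2}/(6d)}.\]
\end{theorem}

These bounds are sharper than (\ref{BA}) for $d\ge31$ and $d\ge13$
respectively. The first holds for every $\alpha$ of irrationality
exponent $2$, and is a case of the following estimate.

\begin{theorem}\label{gen}
Let $j\ge2$ be an integer, and suppose that (\ref{app}) holds with
\[N^{9j/5-1/2}\le b\le N^{d-2j}.\]
Then for any $\ep>0$ we have
\[S(\alpha,N)\ll_{f,\ep}N^{n-\rho2^{j-d}/(4d)+\ep}.\]
\end{theorem}

Birch used (\ref{BW}) to count the zeros of a form with
$\rho>(d-1)2^d$. After work of Browning and Prendiville \cite{BP}, the
condition was recently relaxed to $\rho\ge2^{d+1}-3$ by Diao and
Wurzinger \cite{DW}. We do not improve on their result, since Theorem
\ref{gen} gains little when $b$ is a bounded power of $N$. For suitable
Diophantine inequalities, however, such denominators can be avoided,
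and exponentially fewer variables suffice.

\begin{theorem}\label{ineq}
Let $F$ and $G$ be integral forms of degree $d\ge15$, in $n_1$ and
$n_2$ variables, each of rank at least $8d^22^{32d/37}$. Let
$\lambda\in\R-\Q$ be algebraic. Then there is a constant $J\ge0$ such
that, for each fixed $\xi>0$, the inequality
\[|F(\x)-\lambda G(\y)|<\xi\]
has $(2\xi J+o(1))N^{n_1+n_2-d}$ integer solutions with
$|\x|,|\y|\le N$. If $F(\x)-\lambda G(\y)$ has a non-singular real zero
then $J>0$.
\end{theorem}

Here $2^{32/37}=1.821\ldots$.

There are two ingredients in the proofs. The first converts a rational
approximation with a smooth denominator into a bound for $S(\alpha,N)$.
We call an integer $y$-smooth if it has no prime factor exceeding $y$,
and we write $\|x\|$ for the distance from $x$ to $\Z$.

\begin{theorem}\label{vdc}
Let $1\le k\le d-2$, and suppose that there is an $N^{1/(8d)}$-smooth
positive integer $q$ with
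\[qN^{7/8-d}\le\|q\alpha\|\le N^{k-d+1/2}.\]
Then for any $\ep>0$ we have
\[S(\alpha,N)\ll_{f,\ep}N^{n-\rho2^{-k}/(4d)+\ep}.\]
\end{theorem}

This comes from the $q$-analogue of van der Corput's $A^kB$-process.
The $q$-analogue was applied to polynomials in many variables by
Heath-Brown \cite{HB94} and iterated by Marmon \cite{Marmon}. The
closest earlier result is \cite[Proposition 2.1]{DW}, and our $A$-steps
are the same as those used there. That proposition requires
$|\alpha-a/q|\le N^{-d}$, where $q$ has a prime factor of prescribed
size, larger than $N$, to which Deligne's bound is applied. Diao and
Wurzinger bound the measure of the set of $\alpha$ with no such
approximation, which gives no information about an individual $\alpha$.
Our denominators have no large prime factor, so we end with a
$B$-process over the reals.

The second ingredient produces the approximations. Its natural form is
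Theorem \ref{dense} below, which has the following consequence.

\begin{theorem}\label{smooth}
For each $\theta<5/14$ there is a constant $C$ with the following
property. For any $\alpha\in\R-\Q$ there are infinitely many positive
integers $q$ which are $(\log q)^C$-smooth and satisfy
$\|q\alpha\|<q^{-\theta}$.
\end{theorem}

The range $\theta<1/3$ is due to Yau \cite{Yau} for $q^\ep$-smooth
numbers, and to Baker \cite{Baker} in the above form. Nath and Rahaman
\cite{NR} extended it to $\theta<6/17$, using the dispersion method in
the manner of Heath-Brown and Jia \cite{HBJ}. We also use dispersion.
Our gain comes from keeping a sparse set of frequencies inside Cauchy's
inequality, where they treat each frequency separately.

Roughly speaking, an approximation exponent $\theta$ which is available
at every scale allows one to take $k=d/(1+\theta)$ in Theorem
\ref{vdc}. Thus $\theta=1/3$ would give the base $2^{3/4}=1.681\ldots$
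in Theorem \ref{alg}, while $\theta=5/14$ gives $2^{14/19}<5/3$. For
quadratic irrationals a theorem of Heath-Brown \cite{cubic} provides
$\theta=1$. We do not expect any of our exponents to be optimal.

Throughout, $\ep$ is a small positive number whose value may change
from line to line, and $N$ is large. Implied constants may depend on
$n$, $d$ and $\ep$.

\section{The $A$-Process}
Let $2\le j\le d$ and $H\ge1$. Consider the polynomials
$g=\sum c_\nu\x^\nu\in\Z[\x]$ of degree at most $j$ for which
\begin{equation}\label{ht}
|c_\nu|\le HN^{j-|\nu|},
\end{equation}
where $|\nu|=\nu_1+\dots+\nu_n$ for a multi-index $\nu$. We define
\[M_j(\gamma;H,\sigma)=\sup_{g,\,\mathcal{B}}\;
N^{-n}\Big|\sum_{\x\in\mathcal{B}\cap\Z^n}e(\gamma g(\x))\Big|.\]
Here $\mathcal{B}$ runs over products of sub-intervals of $[-N,N]$, and
$g$ runs over those polynomials above whose homogeneous part of degree
$j$ has rank at least $\sigma$. The zero form has rank $0$.

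\begin{lemma}\label{LA}
Let $j\ge3$, let $q$ be a positive integer, and let $1\le L\le N/q$.
Then there is a constant $C=C(n,d)\ge1$ such that
\[M_j(\gamma;H,\sigma)^2\ll\max_{0\le c\le\sigma}
L^{-c}M_{j-1}(q\gamma;CHL,\sigma-c).\]
\end{lemma}
\begin{proof}
Take $g$ and $\mathcal{B}$ as above. Put $\chi(\x)=e(\gamma g(\x))$ on
$\mathcal{B}$, and $\chi(\x)=0$ elsewhere. Then
\[[L]^n\sum_{\x}\chi(\x)=\sum_{|\x|\le2N}\;\sum_{\h\in[1,L]^n}\chi(\x+q\h).\]
Applying Cauchy's inequality to the outer sum and expanding the square,
we find that
\begin{equation}\label{CS}
\Big|N^{-n}\sum_{\x}\chi(\x)\Big|^2\ll L^{-n}\sum_{|\h|\le L}
\Big|N^{-n}\sum_{\x\in\mathcal{B}\cap(\mathcal{B}-q\h)}
e(q\gamma g_{\h}(\x))\Big|,
\end{equation}
where
\[g_{\h}(\x)=\frac{g(\x+q\h)-g(\x)}{q}=\sum_{|\nu|\ge1}
q^{|\nu|-1}\h^\nu\frac{\partial^\nu g(\x)}{\nu!}\in\Z[\x].\]
Since $q|\h|\le N$, this polynomial satisfies (\ref{ht}) with $j-1$ and
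$CHL$ in place of $j$ and $H$. If $G$ is the part of $g$ of degree $j$,
then the part of $g_{\h}$ of degree $j-1$ is $\h\cdot\nabla G$.

By Browning and Heath-Brown \cite[Lemma 1]{BHB}, the vectors $\h$ for
which $\h\cdot\nabla G$ has rank at most $\sigma-c$ lie on a variety of
dimension at most $n-c$, defined by $O(1)$ equations of degree $O(1)$.
Such a variety has $O(L^{n-c})$ integer points with $|\h|\le L$,
uniformly in its coefficients \cite[Lemma 4]{BHB}. We now sort the
terms of (\ref{CS}) by the rank of $\h\cdot\nabla G$, assigning $c=0$
to those of rank at least $\sigma$. This gives the lemma.
\end{proof}

\section{The $B$-Process}
The polynomials produced by differencing have coefficients which grow
with $N$. We therefore need to bound the set where their gradient is
small, with no dependence on the coefficients. The determinant
comparison in the next proof is an elementary form of the relation
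between transfinite diameter and resultants found by DeMarco and Rumely
\cite{DR}.

\begin{lemma}\label{sub}
Let $P_1,\dots,P_m\in\R[u_1,\dots,u_n]$ have degree at most $\ell$,
where $\ell\ge1$. Suppose that their parts $G_1,\dots,G_m$ of degree
$\ell$ have integer coefficients, and define a variety of codimension
at least $c\ge1$ in $\C^n$. Then for $0<\zeta\le1$ the set
\[E=\{\bu\in[-A,A]^n:\;|P_i(\bu)|\le\zeta\;\;(1\le i\le m)\}\]
has measure $O(\zeta^{c/\ell-\ep})$. The implied constant depends only
on $m,n,\ell,A$ and $\ep$.
\end{lemma}
\begin{proof}
We first reduce to the case $n=c$. By B\'ezout's theorem the cone
$G_1=\dots=G_m=0$ has $O(1)$ components. Hence some hyperplane through
the origin, with integer coefficients of size $O(1)$, contains none of
the components of positive dimension. Repeating this $n-c$ times we
obtain a rational subspace of dimension $c$ and height $O(1)$ which
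meets the cone only at the origin. Take a non-singular integer matrix
with entries $O(1)$ whose first $c$ columns span this subspace. We make
the corresponding substitution and fix the last $n-c$ variables. By
Fubini's theorem we may now assume, after enlarging $A$, that $n=c$ and
that the $G_i$ have no common zero other than the origin.

Fix a large integer $D$, and put
\[M=\binom{D+c}{c},\qquad\Lambda=\sum_{|\nu|\le D}|\nu|=\frac{cDM}{c+1}.\]
Given $M$ points of $E$, let $\mathcal{D}$ be the determinant formed by
evaluating at these points the $M$ monomials of degree at most $D$. We
shall bound $\mathcal{D}$ from above and below.

Any $c$ generic linear combinations of the $G_i$ form a regular
sequence, so the ideal generated by the $G_i$ contains all forms of
degree exceeding $c(\ell-1)$. By induction on $t$, the forms of degree
$t$ are spanned by the products $\bu^\beta G_1^{\kappa_1}\cdots
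G_m^{\kappa_m}$ with $|\beta|<c\ell$ and $|\beta|+\ell|\kappa|=t$. For
each $t\le D$ we select a basis from among these products, and then
replace each $G_i$ by $P_i$. The matrix expressing the resulting $M$
polynomials in terms of monomials is block triangular. Its diagonal
blocks are non-singular integer matrices, so its determinant has
modulus at least $1$. On $E$ each of the polynomials is
$O(\zeta^{|\kappa|})$, with $|\kappa|\ge t/\ell-c$. Hence
\begin{equation}\label{up}
\mathcal{D}\ll_D\zeta^{\Lambda/\ell-cM}.
\end{equation}

For the lower bound write $\mu=\meas E$ and
$\mathcal{L}=\log(2/\zeta)$. We may assume that $\mu\ge\zeta^c$.
Starting from $E_c=E$ we construct sets $E_i\subseteq[-A,A]^i$ and
numbers $\mu_i>0$ as follows. Project $E_i$ onto the first $i-1$
coordinates. The fibres of measure less than
$\frac12(2A)^{1-i}\meas E_i$ account for at most half of $E_i$, and the
measures of the others lie in $O(\mathcal{L})$ dyadic ranges. Thus there
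are $\mu_i$ and $E_{i-1}$ such that every fibre above $E_{i-1}$ has
measure at least $\mu_i$, and
$\mu_i\meas E_{i-1}\gg\mathcal{L}^{-1}\meas E_i$. With
$\mu_1=\meas E_1$ we have $\mu_1\cdots\mu_c\gg\mu\mathcal{L}^{-c}$.

A subset of $\R$ of measure at least $\mu_i$ contains $D+1$ points at
mutual distances at least $\mu_i/(2D+2)$. We can therefore choose
numbers $a(\nu_1,\dots,\nu_i)$, for $0\le\nu_1,\dots,\nu_i\le D$,
successively for $i=1,\dots,c$, so that
\[\big(a(\nu_1),a(\nu_1,\nu_2),\dots,a(\nu_1,\dots,\nu_i)\big)\in E_i,\]
and so that changing $\nu_i$ changes $a(\nu_1,\dots,\nu_i)$ by
$\gg_D\mu_i$. Let $\bu_\nu\in E$ be the point obtained for $i=c$. We
form $\mathcal{D}$ from the points $\bu_\nu$ with $|\nu|\le D$. The
polynomial
\[Q_\nu(\bu)=\prod_{i=1}^c\;\prod_{0\le t<\nu_i}
\big(u_i-a(\nu_1,\dots,\nu_{i-1},t)\big)\]
differs from $\bu^\nu$ by terms of lower degree. It vanishes at
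$\bu_{\nu'}$ whenever $\nu'$ precedes $\nu$ lexicographically. Thus
\[|\mathcal{D}|=\prod_{|\nu|\le D}|Q_\nu(\bu_\nu)|
\gg_D(\mu_1\cdots\mu_c)^{\Lambda/c}.\]
Comparison with (\ref{up}) gives
$\mu\ll_D\mathcal{L}^c\zeta^{c/\ell-c(c+1)/D}$, and it remains to take
$D$ large in terms of $\ep$.
\end{proof}

We can now carry out the $B$-process.

\begin{lemma}\label{LB}
Let $2\le j\le d$ and $\tau=|\gamma|N^j$. If $H\le\tau\le N^{9/10}/H$
then
\[M_j(\gamma;H,\sigma)\ll(\tau/H)^{-\sigma/(2j)+\ep}.\]
\end{lemma}
\begin{proof}
Take $g$ and $\mathcal{B}$ as in the definition of $M_j$, and let $G$
be the part of $g$ of degree $j$. The function $\Phi=\gamma g$ satisfies
$\partial^\nu\Phi\ll\tau HN^{-|\nu|}$ on $[-2N,2N]^n$. In particular
$|\partial_i\Phi|\le1/2$ there. Put $L=N(\tau H)^{-1/2}$, and cover
$\mathcal{B}$ by disjoint cubes $\mathcal{C}\subseteq[-2N,2N]^n$ of side
$L$. For any real point $\z\in\mathcal{C}$ we may write
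\[\Phi(\x)=\Phi(\z)+\nabla\Phi(\z)\cdot(\x-\z)+\Phi_1(\x),\]
where $\partial^\nu\Phi_1\ll L^{-|\nu|}$ on $\mathcal{C}$ for all $\nu$.
We remove $e(\Phi_1(\x))$ by partial summation in each variable, and
obtain
\[\sum_{\x\in\mathcal{B}\cap\mathcal{C}}e(\Phi(\x))\ll
\prod_{i=1}^n\min\big(L,|\partial_i\Phi(\z)|^{-1}\big).\]
Averaging over $\z\in\mathcal{C}$ and summing over the cubes gives
\begin{equation}\label{int}
N^{-n}\sum_{\x\in\mathcal{B}}e(\Phi(\x))\ll\int_{[-2,2]^n}
\prod_{i=1}^n\min\Big(1,\frac{1}{W|P_i(\bu)|}\Big)\,d\bu,
\end{equation}
where $W=(\tau/H)^{1/2}$ and $P_i(\bu)=N^{1-j}(\partial_ig)(N\bu)$. The
part of $P_i$ of degree $j-1$ is the integral form $\partial_iG$.

Let $\zeta=W^{-(j-1)/j}$. Split the region of integration according to
the set $I$ of indices for which $|P_i(\bu)|>\zeta$. On the
corresponding piece the integrand is at most $W^{-\#I/j}$, which
suffices if $\#I\ge\sigma$. Otherwise we note that each homogeneous
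equation lowers the dimension of a cone by at most one. The forms
$\partial_iG$ with $i\notin I$ therefore define a variety of
codimension at least $\sigma-\#I$, and Lemma \ref{sub} shows that the
piece has measure $O(W^{-(\sigma-\#I)/j+\ep})$. So the integral in
(\ref{int}) is $O(W^{-\sigma/j+\ep})$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vdc}]
Multiplying $q$ by a suitable power of $2$, we may suppose that
\[\tfrac12N^{k-d+1/2}<\|q\alpha\|\le N^{k-d+1/2}.\]
This does not alter the ratio $q/\|q\alpha\|$, so that
$q\le N^{k-3/8}$. We now distribute the prime factors of $q$ among
$q_1,\dots,q_k$ in turn, moving on from $q_i$ when the next prime would
take it above $N^{1-1/(4d)}$. If any prime were left over, each $q_i$
would exceed $N^{1-3/(8d)}$, and we would have $q>N^{k-3/8}$. Hence
\[q=q_1\cdots q_k,\qquad q_i\le N^{1-1/(4d)}.\]

For $0\le i\le k$ set
\[L_i=N^{2^{i-k}/(4d)},\qquad H_i=C^iH_0L_1\cdots L_i,\]
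where $H_0$ is the largest modulus of a coefficient of $f$. Then
$q_iL_i\le N$ for $i\ge1$, and $H_k\ll_fN^{1/(2d)}$. We claim that
\begin{equation}\label{ind}
M_{d-i}(q_1\cdots q_i\alpha;H_i,\sigma)\ll_fN^\ep L_i^{-\sigma}
\qquad(0\le\sigma\le n).
\end{equation}
For $i=k$ we may replace $q\alpha$ by $\pm\|q\alpha\|$, since the
polynomials have integer coefficients. Lemma \ref{LB} then applies with
$j=d-k$ and $\tau\asymp N^{1/2}$. As $j\le d-1$ we have
\[(\tau/H_k)^{1/(2j)}\gg_fN^{(d-1)/(4dj)}\ge L_k,\]
which gives (\ref{ind}). If (\ref{ind}) holds for some $i\ge1$, then
Lemma \ref{LA} yields
\[M_{d-i+1}(q_1\cdots q_{i-1}\alpha;H_{i-1},\sigma)^2
\ll_fN^\ep L_i^{-\sigma}=N^\ep L_{i-1}^{-2\sigma}.\]
The claim follows by downward induction. The theorem is the case $i=0$,
$\sigma=\rho$.
\end{proof}

\section{Denominators Which Factorize}
In this section we find approximations whose denominators are products
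of three factors, drawn from arbitrary dense sets.

\begin{theorem}\label{dense}
Let $0<\eta\le1/40$, and let $Y$ be sufficiently large in terms of
$\eta$. Suppose that (\ref{app}) holds with $b\ge Y^{9+40\eta}$. Let
$\mathcal{R}\subseteq[1,Y]$, $\mathcal{S}\subseteq[1,Y^4]$ and
$\mathcal{U}\subseteq[1,b]$ be sets of integers with
\[\#\mathcal{R}\ge Y^{1-\eta},\qquad\#\mathcal{S}\ge Y^{4-\eta},\qquad
\#\mathcal{U}\ge bY^{-\eta}.\]
Then there are $r\in\mathcal{R}$, $s\in\mathcal{S}$ and
$u\in\mathcal{U}$ such that
\[Y^{-5}\le\|rsu\alpha\|\le2Y^{-5+10\eta}.\]
\end{theorem}

We need an estimate for Kloosterman fractions. As usual $\overline{w}$
denotes the inverse of $w$ modulo the denominator.

\begin{lemma}\label{LK}
Let $1\le R\le V$, and let $\mathcal{T}$ be a set of at most $T$
non-zero integers of modulus at most $V^3$. For any complex coefficients
of modulus at most $1$, the sum
\[\Sigma=\sum_{t\in\mathcal{T}}\;\sum_{r\le R}\;\sum_{s\le V/R}\;
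\sum_{\substack{w\le V\\ (w,rs)=1}}A_tB_rC_sD_w\,
e\Big(\frac{t\overline{w}}{rs}\Big)\]
satisfies
\[\Sigma\ll V^{2+\ep}\big\{(T/R)^{1/2}+T(R/V)^{1/4}\big\}.\]
\end{lemma}
\begin{proof}
Cauchy's inequality in $s$ and $w$ gives
\begin{equation}\label{K1}
|\Sigma|^2\le\frac{V^2}{R}\sum_{t,t'\in\mathcal{T}}\;\sum_{r,r'\le R}\;
\sum_{s\le V/R}\Big|\sum_{\substack{w\le V\\ (w,rr's)=1}}
e\Big(\frac{h\overline{w}}{rr's}\Big)\Big|,
\end{equation}
where $h=tr'-t'r$. By the divisor bound there are $O(V^\ep TR)$
quadruples with $h=0$, and they contribute $O(V^{4+\ep}T/R)$.

When $h\ne0$ we complete the inner sum. The zero frequency gives a
Ramanujan sum, and Weil's bound for Kloosterman sums applies to the
others. This produces the standard estimate
\[\sum_{\substack{w\le V\\ (w,c)=1}}e\Big(\frac{h\overline{w}}{c}\Big)
\ll\frac{(h,c)}{c}V+c^{1/2+\ep}.\]
For $c=rr's$ we have $c\le RV$ and $(h,c)/c\le(h,s)/s$. Since
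$\sum_{s\le V}(h,s)/s\ll V^\ep$, the sum over $s$ in (\ref{K1}) is
\[\ll V^\ep\big(V+V^{3/2}R^{-1/2}\big)\ll V^{3/2+\ep}R^{-1/2}.\]
These terms therefore contribute $O(V^{7/2+\ep}T^2R^{1/2})$, which
completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dense}]
We discard the elements of $\mathcal{R}$ below $\frac12Y^{1-\eta}$ and
those of $\mathcal{S}$ below $\frac12Y^{4-\eta}$. At least half of each
set remains. Let $\omega(v)\ll Y^\ep$ be the number of representations
$v=rs$ with $r\in\mathcal{R}$ and $s\in\mathcal{S}$, and put
\[V=Y^5,\qquad K=Y^{10\eta},\qquad\Delta=K/V^2.\]
Fix a smooth function $\phi\ge0$, supported in $[1,2]$ and with integral
$1$. As in Jutila's circle method \cite{Jutila} we consider the periodic
function
\[\Psi(z)=\sum_v\omega(v)\sum_{\substack{m\in\Z\\ (m,v)=1}}
\phi\Big(\frac{z-m/v}{\Delta}\Big).\]
If $\Psi(u\alpha)\ne0$, there is a product $v=rs$ with
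$\Delta v\le\|uv\alpha\|\le2\Delta v$. Since
$\frac14VY^{-2\eta}\le v\le V$ this gives the required inequalities. We
shall therefore assume that $\Psi(u\alpha)=0$ for all
$u\in\mathcal{U}$, and reach a contradiction.

The Fourier coefficients of $\Psi$ are
\[\widehat\Psi(t)=\Delta\widehat\phi(\Delta t)\sum_v\omega(v)c_v(t),\]
where $c_v(t)$ is the Ramanujan sum. The mean value
$\mu=\widehat\Psi(0)$ thus satisfies $KY^{-4\eta-\ep}\ll\mu\le K$. For
$t\ne0$ the bound $|c_v(t)|\le(v,t)$ yields
\begin{equation}\label{FC}
\widehat\Psi(t)\ll(Y|t|)^\ep\Delta V(1+\Delta|t|)^{-2}.
\end{equation}
Let $\Theta=(\Psi-\mu)^2$. Parseval's identity and (\ref{FC}) show that
$\widehat\Theta(0)\ll Y^\ep K$.

Choose a Schwartz function $\psi\ge0$ such that $\psi\ge1$ on $[0,1]$
and $\widehat\psi$ is supported in $[-1,1]$. By our assumption and
Poisson summation,
\begin{equation}\label{low}
KY^{\eta-\ep}\ll Y^{-\eta}\mu^2\le\frac1b\sum_{u\in\Z}\psi(u/b)\Theta(u\alpha)
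=\sum_{t\in\Z}\kappa(t)\widehat\Theta(t).
\end{equation}
Here $\kappa(t)=\sum_{m\in\Z}\widehat\psi(b(m-t\alpha))$ is $O(1)$, and
vanishes unless $\|t\alpha\|\le1/b$. We shall show that the right-hand
side of (\ref{low}) is $O(Y^\ep K)$.

We have already dealt with $t=0$. For each fixed $i$ we have
$\Theta^{(i)}\ll_iV^4\Delta^{-i}$, so the terms with
$|t|>V^2=K/\Delta$ contribute $O(1)$. There remains the set
\[\mathcal{T}=\{t:\;0<|t|\le V^2,\;\|t\alpha\|\le1/b\}.\]
By (\ref{app}) any $b$ consecutive integers include $O(1)$ elements of
$\mathcal{T}$. Hence
\begin{equation}\label{T}
T:=\#\mathcal{T}\ll1+V^2/b\ll YK^{-4}.
\end{equation}

For $t\in\mathcal{T}$ we have
$\widehat\Theta(t)=\widehat{\Psi^2}(t)-2\mu\widehat\Psi(t)$. By
(\ref{FC}) the second term contributes $O(Y^\ep TK\Delta V)=O(1)$ to
(\ref{low}). For the first, we substitute $z=m/v+\Delta y$ to find that
\[\widehat{\Psi^2}(t)=\Delta\int\phi(y)e(-\Delta ty)\sum_{|l|\le K}\;
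\sum_{v,v'}\omega(v)\omega(v')\,
\phi\Big(y+\frac{l}{\Delta vv'}\Big)X_l(t;v,v')\,dy,\]
where
\[X_l(t;v,v')=\sum_{\substack{0\le m<v,\;\;mv'-m'v=l\\ (m,v)=(m',v')=1}}
e(-tm/v).\]
If $l=0$ then $v=v'$ and $X_0=c_v(t)$. These terms contribute
$O(Y^\ep T\Delta V)=O(1)$.

Now fix $l\ne0$ and $y\in[1,2]$. As a function of $\log x$, the weight
$\phi(y+l/(\Delta x))$ has bounded derivatives of each order. Multiply
it by a smooth cut-off which equals $1$ for $1\le x\le V^2$, and apply
Mellin inversion. At the cost of a factor $O(\log Y)$ this replaces the
weight by $(vv')^{i\vartheta}$, for some real $\vartheta$ independent of
$t,v,v'$.

We detect the coprimality conditions in $X_l$ with the M\"obius
function, summing over $g_1\mid(m,v)$ and $g_2\mid(m',v')$. Put
$g_3=(v/g_1,v'/g_2)$. Then $g_1g_2g_3\mid l$, and we may write
\[v=g_1g_3w,\qquad v'=g_2g_3w',\qquad l=g_1g_2g_3l',\qquad(w,w')=1.\]
The equation $mv'-m'v=l$ says that $m/g_1$ runs over the $g_3$ residues
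modulo $g_3w$ which are congruent to $l'\overline{w'}$ modulo $w$. The
sum over $m$ therefore vanishes unless $g_3\mid t$, in which case it is
\[g_3\,e\Big(-\frac{(t/g_3)l'\overline{w'}}{w}\Big).\]
Finally we write $v=rs$, and fix $g_4=(r,g_1g_3)$ and $g_5=g_1g_3/g_4$.
The condition $g_1g_3\mid rs$ becomes $g_5\mid s$, and
$w=(r/g_4)(s/g_5)$.

There are $O(Y^\ep)$ choices for $g_1,\dots,g_4$. For each of them, the
sum over $t,r,s,v'$ is $O(Y^\ep K)$ times a sum of the type in Lemma
\ref{LK}. It has $R=Y$, and its variables are $-tl'/g_3$, $r/g_4$,
$s/g_5$ and $w'$. In view of (\ref{T}) the lemma bounds such a sum by
\[\ll V^{2+\ep}\big\{(T/Y)^{1/2}+T/Y\big\}\ll V^{2+\ep}K^{-2}.\]
The terms with $0<|l|\le K$ thus contribute
\[\ll Y^\ep\Delta\cdot K\cdot K\cdot V^2K^{-2}=Y^\ep K\]
to (\ref{low}). We conclude that $KY^{\eta-\ep}\ll Y^\ep K$, which is
false for small $\ep$ and large $Y$.
\end{proof}

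\begin{proof}[Proof of Theorem \ref{smooth}]
We may assume that $\theta>0$. Choose $0<\eta\le1/40$ with
$\theta(14+40\eta)<5-10\eta$, and put $C=11/\eta$. Let $b$ be the
denominator of a convergent to $\alpha$, and define $Y$ by
$b=Y^{9+40\eta}$. If $x$ is a fixed positive power of $Y$, the number of
$(\log Y)^C$-smooth integers up to $x$ is $x^{1-1/C+o(1)}$; see
\cite{HT}. For large $b$ we may therefore apply Theorem \ref{dense} to
the sets of such integers in $[1,Y]$, $[Y,Y^4]$ and $[1,b]$. The product
$q=rsu$ satisfies $Y\le q\le Y^{14+40\eta}$, so it is
$(\log q)^C$-smooth and has $\|q\alpha\|<q^{-\theta}$. Letting $b$ tend
to infinity gives infinitely many such $q$.
\end{proof}

\section{Deduction of Theorems \ref{alg} and \ref{gen}}
For Theorem \ref{gen} we apply Theorem \ref{dense} with
\[Y^5=N^{j-7/16},\qquad\eta=\frac{1}{40d}.\]
The hypothesis implies that $j<d$, whence $Y^{40\eta}\le N^{1/5}$ and
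\[Y^{9+40\eta}\le N^{9j/5-63/80+1/5}\le b.\]
Let $\mathcal{R},\mathcal{S},\mathcal{U}$ consist of the
$N^{1/(8d)}$-smooth integers in the relevant intervals. As the intervals
have length at most $N^d$, Dickman's theorem shows that these sets have
density $\gg1$. We obtain an $N^{1/(8d)}$-smooth integer $q\le Y^5b$
for which
\[qN^{7/8-d}\le N^{7/16-j}\le\|q\alpha\|\le2N^{7/16-j+1/20}\le N^{1/2-j}.\]
Theorem \ref{gen} now follows from Theorem \ref{vdc} with $k=d-j$.

For the first part of Theorem \ref{alg} take $j=[5d/19]\ge2$. Then
$9j/5\le d-2j$, so the endpoints of the range for $b$ in Theorem
\ref{gen} have ratio at least $N^{1/2}$. By Roth's theorem consecutive
convergents to $\alpha$ have denominators satisfying
$b'\ll_\alpha b^{1+\ep}$. The range therefore contains one of these
denominators once $N$ is large. It remains to observe that
\[2^{d-j}<2^{1+14d/19}<2(5/3)^d.\]

For the second part we use the following result of Heath-Brown
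\cite[Theorem 3]{cubic}; see also \cite[Theorem 3]{quartic}.

\begin{lemma}\label{HB}
Let $\alpha$ be a real quadratic irrational and let $\delta>0$. For
every positive integer $Q$ there is a $q^\delta$-smooth positive integer
$q\le Q$ with $\|q\alpha\|\ll_{\alpha,\delta}Q^{-1}$.
\end{lemma}

We take $Q=[N^{d/2-9/20}]$ and $\delta=1/(4d^2)$, so that $q$ is
$N^{1/(8d)}$-smooth. Liouville's inequality gives
$\|q\alpha\|\gg_\alpha Q^{-1}$. Thus
\[q/\|q\alpha\|\ll_\alpha N^{d-9/10}\qquad\text{and}\qquad
\|q\alpha\|\ll_\alpha N^{-d/2+9/20}.\]
For large $N$ the conditions of Theorem \ref{vdc} therefore hold with
$k=[(d+1)/2]$. Since $4\cdot2^k<6\cdot2^{d/2}$, the second part of
Theorem \ref{alg} follows.

\section{Deduction of Theorem \ref{ineq}}
We follow the method of Davenport and Heilbronn \cite{DH}. Fix $T\ge1$.
In this section implied constants may depend on $F,G,\lambda,\xi$ and
$T$. Selberg's construction \cite{Vaaler} gives a continuous integrable
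majorant $\psi_+$ and minorant $\psi_-$ for the characteristic function
of $(-\xi,\xi)$, such that $\widehat\psi_\pm$ is supported in $[-T,T]$
and $\widehat\psi_\pm(0)=2\xi\pm T^{-1}$. The number of solutions thus
lies between the two values of
\begin{equation}\label{DHI}
\int_{-T}^T\widehat\psi_\pm(t)\,S_F(t,N)\,S_G(-\lambda t,N)\,dt.
\end{equation}

In the range $|t|\le N^{7/8-d}$ we put $t=\gamma N^{-d}$. For fixed
$\gamma$ we have
\[N^{-n_1}S_F(t,N)\to I_F(\gamma):=\int_{[-1,1]^{n_1}}e(\gamma F(\bu))\,d\bu\]
as $N\to\infty$, and similarly for $G$. Moreover Lemma \ref{LB}, with
$j=d$, shows that $N^{-n_1}S_F(t,N)\ll(1+|\gamma|)^{-2}$ throughout the
range. By dominated convergence the contribution to (\ref{DHI}) is
\[\big\{(2\xi\pm T^{-1})J+o(1)\big\}N^{n_1+n_2-d},\qquad
J=\int_{-\infty}^\infty I_F(\gamma)I_G(-\lambda\gamma)\,d\gamma.\]
The last integral converges absolutely. Hence the image of Lebesgue
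measure on $[-1,1]^{n_1+n_2}$ under $F-\lambda G$ has a continuous
density, whose value at the origin is $J$. So $J\ge0$. A non-singular
real zero may be scaled to lie inside the box, and the implicit function
theorem then gives $J>0$.

For the remaining $t$ we put $j=[5d/37]\ge2$ and $k=d-j$. Both forms
have rank exceeding $4d^22^k$, so that the saving in Theorems \ref{gen}
and \ref{vdc} is more than $N^d$, by a fixed power of $N$. We shall show
that one of these theorems always applies to $S_F(t,N)$ or to
$S_G(-\lambda t,N)$. When $N^{7/8-d}\le|t|\le N^{1/2-j}$ we can use
Theorem \ref{vdc} with $q=1$.

Suppose then that $N^{1/2-j}<|t|\le T$, and write $B=N^{d-2j}$ and
$Z=N^{9j/5-1/2}$. By Dirichlet's theorem there are reduced fractions
$a/b$ and $a'/b'$ with $b,b'\le B$ and
\[|bt-a|\le B^{-1},\qquad|b'\lambda t-a'|\le B^{-1}.\]
If $b\ge Z$ or $b'\ge Z$ then Theorem \ref{gen} applies. Otherwise we
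have $ab'\ll Z^2$, and $a\ne0$ because $|t|>B^{-1}$. Roth's theorem then
gives
\[Z^{-2-\ep}\ll|ab'\lambda-a'b|
=|b'\lambda(a-bt)+b(b'\lambda t-a')|\ll Z/B.\]
However $37j/5\le d$, whence $Z^3\le BN^{-3/2}$. So this case cannot
occur for large $N$.

The range $N^{7/8-d}\le|t|\le T$ therefore contributes
$o(N^{n_1+n_2-d})$ to (\ref{DHI}). Since $T$ may be taken arbitrarily
large, Theorem \ref{ineq} follows.

\end{document}
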